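\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\MM}{\mathsf M}
\newcommand{\PP}{\mathsf P}
\newcommand{\dv}{\,d\bar v}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Global radial solutions to the Landau--Coulomb equation]{Global radial solutions to the Landau--Coulomb equation in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\setcounter{tocdepth}{1}

\begin{abstract}
We show that radial solutions of the spatially homogeneous Landau--Coulomb equation
$$
\partial_t f = A[f]:\nabla^2 f+f^2,\qquad v\in\R^d,
$$
do not blow up in any dimension $d\ge 3$. Every radial measure of finite mass and energy, other than a Dirac mass, gives rise to a global classical solution which converges to the Maxwellian. The data need not be small or monotone. For $d\ge5$ the Fisher information, which rules out blow-up when $d=3$, is supercritical. We replace it with a maximum principle for the mean inverse temperature of centered balls.
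\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $d\ge3$. This paper concerns the spatially homogeneous Landau equation
\begin{equation}\label{eq:landau}
\partial_t f=\nabla\cdot\big(A[f]\nabla f-f\,\nabla\cdot A[f]\big)=A[f]:\nabla^2f+f^2
\end{equation}
for a density $f(t,v)\ge0$ on $\R^d$, where
$$
A[f](v)=\frac{1}{(d-1)|S^{d-1}|}\int_{\R^d}|w|^{2-d}\Big(I-\frac{w\otimes w}{|w|^2}\Big)f(v-w)\,dw .
$$
Among the Landau equations with kernels $|w|^{\gamma+2}$, $-d\le\gamma\le0$, this is the most singular one. Following \cite{GG19} we call it the Coulomb case. The mass $\int f\,dv$ and the energy $\int|v|^2f\,dv$ are conserved, and the Maxwellians are stationary.

The term $f^2$ raises the question whether solutions can become unbounded in finite time. The known regularity criteria in general dimension are conditional; see Silvestre \cite{S17}, Gualdani and Guillen \cite{GG19}, and Alonso, Bagland, Desvillettes and Lods \cite{ABDL}. The threshold for such criteria can be read off from scaling. The map $f\mapsto\lambda^2f(\lambda^2t,\lambda v)$ preserves both the equation and the size of $A[f]$, and the Lebesgue norm it leaves invariant is that of $L^{d/2}$. Mass, energy and entropy do not control this norm.

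In the physical dimension $d=3$ the question was open for a long time, even for radial solutions. Gualdani and Guillen \cite{GG16} obtained conditional bounds for radial decreasing solutions from a comparison principle for the mass function. Guillen and Silvestre \cite{GS} then excluded blow-up for general data, by proving that the Fisher information $\int|\nabla f|^2/f\,dv$ does not increase. We refer to \cite{V25} for a survey of that method.

It meets two obstacles in higher dimensions. First, the Fisher information is multiplied by $\lambda^{4-d}$ under the scaling above. So it is critical for $d=4$ and supercritical for $d\ge5$. Second, its monotonicity is derived under the condition $\gamma^2\le4\Lambda_d$, where $\Lambda_d\le2d$ is a Bakry--\'Emery constant for even functions on the sphere \cite{GS,Ji}. With $\gamma=-d$ this fails for all $d\ge9$. To our knowledge, global regularity for large data has been open for $d\ge4$, with or without radial symmetry.

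We settle the radial problem in all dimensions. By a \emph{radial solution} on $(0,T)$ we mean a solution $f\ge0$, $f\not\equiv0$, which is radial in $v$, has continuous derivatives $\partial_v^\alpha f$ and $\partial_t\partial_v^\alpha f$ for every $\alpha$, and for which $\int(1+|v|^2)f\,dv$ is locally bounded on $(0,T)$. We write $\la v\ra=(1+|v|^2)^{1/2}$.

\begin{theorem}\label{thm:main}
Let $d\ge3$. Let $\mu\ge0$ be a radial measure on $\R^d$ with $\int\la v\ra^2d\mu<\infty$ which is not a multiple of $\delta_0$. Then \eqref{eq:landau} has a positive radial solution on $(0,\infty)$, with the mass and energy of $\mu$, such that $f(t)\,dv\rightharpoonup\mu$ as $t\to0$. For every $\tau>0$,
\begin{equation}\label{eq:mainbound}
\sup_{t\ge\tau}\,\sup_{v\in\R^d}\,\la v\ra^{\frac d2-1}f(t,v)<\infty .
\end{equation}
If $f_\infty$ is the centered Maxwellian with the mass and energy of $\mu$, then
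$$
\lim_{t\to\infty}\Big(\|f(t)-f_\infty\|_{L^\infty}+\|\la v\ra^2(f(t)-f_\infty)\|_{L^1}\Big)=0 .
$$
If moreover $\mu=f_0\,dv$ with $f_0\in C^\infty\cap L^\infty$, then $f$ is bounded and continuous on $[0,\infty)\times\R^d$. For each $T$, it is the only radial solution with initial value $f_0$ that is bounded and continuous on $[0,T]\times\R^d$.
\end{theorem}

The theorem rests on a new monotone quantity. For a positive radial $f$ set
\begin{equation}\label{eq:beta}
\beta(t,r)=\frac{-\int_{|v|<r}v\cdot\nabla f\,dv}{\int_{|v|<r}|v|^2f\,dv},\qquad \beta^*(t)=\sup_{r>0}\beta(t,r).
\end{equation}
For the Maxwellian $e^{-|v|^2/2\Theta}$ one has $\beta\equiv1/\Theta$. Thus $\beta(t,r)$ is a mean inverse temperature of the ball of radius $r$. The next result says that the coldest ball never gets colder.

\begin{theorem}\label{thm:mon}
Let $d\ge3$, and let $f$ be any radial solution of \eqref{eq:landau} on $(0,T)$, $T\le\infty$. Then $\beta^*(t)$ is finite and non-increasing, and
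\begin{equation}\label{eq:morrey}
\int_{|v|<r}f(t,v)\,dv\le\frac{2}{d-2}\big(\beta^*(t)\,r^2\big)^{d/2}\int_{\R^d}f(t,v)\,dv,\qquad r>0 .
\end{equation}
Moreover $\la v\ra^{d/2-1}f$ is bounded on $[\tau,T)\times\R^d$ for every $\tau>0$.
\end{theorem}

The bound \eqref{eq:morrey} has the scaling of $L^\infty$, which is why the dimension plays no role. The proof also gives $\beta^*(t)\lesssim1/t$ for small $t$. This is an estimate in the manner of Aronson--B\'enilan \cite{AB} and Li--Yau \cite{LY}, and it lets us start from a measure.

\begin{remark}
Put $E=|v|^2/2$ and $q(E)=|v|^d/d$. For radial $f$, equation \eqref{eq:landau} reads
$$
q'(E)\,\partial_tf=\partial_E\int_0^\infty\min\{q(E),q(E_*)\}\,\big(f_*\,\partial_Ef-f\,\partial_{E_*}f_*\big)\,dE_* .
$$
This is H\'enon's orbit-averaged collision equation \cite{H} in a fixed potential with phase volume $q$. A harmonic well in $\R^3$ has $q\propto E^3$. The radial problem with $d=6$ therefore describes three-dimensional Coulomb collisions in such a well.
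\end{remark}

Our argument needs radial symmetry, and we do not settle the problem for general data when $d\ge4$. For $d=3$ the absence of blow-up is contained in \cite{GS}, and there we claim only the monotonicity of $\beta^*$ as new.

Two ingredients come from earlier work. The reduction of the radial equation to scalar coefficients is classical when $d=3$ \cite{MRC}. To keep the diffusion non-degenerate for short times we follow the mass in a fixed annulus, as Krieger and Strain \cite{KS} do for an isotropic model of \eqref{eq:landau}.

Throughout, $X\lesssim Y$ stands for $X\le CY$, and $X\approx Y$ for $X\lesssim Y\lesssim X$. We identify a radial function with its profile in $r=|v|$. We use the measure $d\bar v=dv/|S^{d-1}|$, so that $\int g\dv=\int_0^\infty g\,r^{d-1}dr$. Section \ref{sec:local} contains the radial form of the equation, local existence for a viscous approximation, and uniqueness. In Section \ref{sec:global} we prove the maximum principle and deduce both theorems.

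\section{Local existence theory}\label{sec:local}

For radial $f\ge0$ define
$$
M(r)=\int_0^rf\,s^{d-1}ds,\qquad P(r)=\int_0^rf\,s^{d+1}ds,\qquad B(r)=\int_r^\infty f\,s\,ds .
$$
Put $\MM=M(\infty)$, $\PP=P(\infty)$, and
\begin{equation}\label{eq:coef}
m=r^{-d}M,\qquad p=r^{-d-2}P,\qquad a=\tfrac1d\big(r^{-d}P+B\big).
\end{equation}
For $0\le\eps\le1$ we consider
\begin{equation}\label{eq:visc}
\partial_tf=\nabla\cdot\big((a+\eps)\nabla f+mfv\big)=(a+\eps)\Delta f+(m-p)\,v\cdot\nabla f+f^2 .
\end{equation}
We check below that for $\eps=0$ this is \eqref{eq:landau}. Radial solutions of \eqref{eq:visc} are defined as in the introduction.

\begin{prop}\label{prop:local}
Let $0<\eps\le1$. Let $f_0\ge0$, $f_0\not\equiv0$, be continuous and radial, with $N=\sup\la v\ra^{d+3}f_0<\infty$. Then there are $T=T(d,N)>0$ and a radial solution of \eqref{eq:visc} on $(0,T)$ which is continuous on $[0,T]\times\R^d$ and satisfies
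$$
f(0)=f_0,\qquad f\le2N\la v\ra^{-d-3}.
$$
If a solution obtained by repeating this construction satisfies $f\le L$ and $\MM\le L$ on $[0,t]$, then
\begin{equation}\label{eq:weight}
f(t,v)\le Ne^{C_d(1+L)t}\la v\ra^{-d-3}.
\end{equation}
\end{prop}

\subsection{Some facts about radial solutions}
Differentiating \eqref{eq:coef} gives
\begin{equation}\label{eq:ident}
\partial_ra=-rp,\qquad d\,m+r\partial_rm=f,\qquad d\,a+r\partial_ra=B .
\end{equation}
The first two identities show that the two forms of \eqref{eq:visc} agree. From the definitions we also have
\begin{equation}\label{eq:easy}
0\le p\le m\le\min\{\sup f,\ \MM r^{-d}\},\qquad a\le\min\{\MM r^{2-d},\ \PP r^{-d}\}.
\end{equation}
Hence, for every $\rho>0$,
\begin{equation}\label{eq:a0}
a(r)=\int_r^\infty p\,s\,ds\le\frac{\rho^2}{2}\sup m+\frac{\MM\rho^{2-d}}{d-2}.
\end{equation}
Since $a$ is non-increasing in $r$, for every $R>0$,
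\begin{equation}\label{eq:alow}
a(r)\ge\tfrac1d\,P(R)\max\{r,R\}^{-d}.
\end{equation}

We now reduce \eqref{eq:landau} to \eqref{eq:visc}. Newton's theorem gives $\operatorname{tr}A[f]=r^{2-d}M+B$. Differentiating the kernel, we get
$$
\nabla\cdot A[f]=\frac1{d-2}\nabla\operatorname{tr}A[f]=-mv .
$$
By symmetry $A[f]v=\tilde a(r)v$ for a scalar $\tilde a$, and
$$
d\,\tilde a+r\partial_r\tilde a=\nabla\cdot(A[f]v)=-r^2m+\operatorname{tr}A[f]=B .
$$
Both $\tilde a$ and $a$ are bounded near $r=0$, so $\tilde a=a$ by \eqref{eq:ident}. Since $\nabla f$ is parallel to $v$, equation \eqref{eq:landau} is \eqref{eq:visc} with $\eps=0$.

Let $f$ be a radial solution of \eqref{eq:visc}, and let $\phi$ be smooth and radial with bounded second derivatives. Then
\begin{equation}\label{eq:weak}
\frac{d}{dt}\int\phi f\dv=\int f\big((a+\eps)\Delta\phi-(m+p)\,r\partial_r\phi\big)\dv .
\end{equation}
For compactly supported $\phi$ this is an integration by parts. The general case follows by truncation, because $a$ and $r^2(m+p)$ are bounded for $r\ge1$. We record three consequences.

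\emph{Conservation laws and positivity.} Take $\phi=1$ and $\phi=r^2$. We have
$$
\int f\big(d\,a-r^2p-r^2m\big)\dv=\int_0^\infty\partial_r(MB)\,dr=0,
$$
and therefore
\begin{equation}\label{eq:cons}
\MM'=0,\qquad\PP'=2d\eps\MM .
\end{equation}
In particular $\MM>0$ at all times, so $a>0$. The strong maximum principle then gives $f>0$.

\emph{Energy near the origin.} Suppose that $f(t)\,dv\rightharpoonup\mu$ as $t\to0$. Let $\phi\in C_c^\infty(\{0<|v|<R_0\})$ be radial, with $0\le\phi\le|v|^2$ and $\int\phi\,d\mu\ge2c_0|S^{d-1}|>0$. By \eqref{eq:easy}, the right side of \eqref{eq:weak} is bounded in terms of $\phi$ and $\MM$. Thus
\begin{equation}\label{eq:annulus}
P(t,R_0)\ge c_0\qquad\text{for }0<t\le t_0,
\end{equation}
where $t_0>0$ depends only on $d$, $\phi$, $c_0$ and an upper bound for $\MM$.

\emph{Energy near infinity.} Fix a smooth non-decreasing $\phi$ with $\phi=0$ on $[0,1]$ and $\phi=r^2$ on $[2,\infty)$. Put $\phi_R(r)=R^2\phi(r/R)$. The drift term in \eqref{eq:weak} is then non-positive, and $\MM-M(R)\le\PP R^{-2}$. By \eqref{eq:easy},
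\begin{equation}\label{eq:tail}
\frac{d}{dt}\int\phi_Rf\dv\le C_d\big(\eps+\PP R^{-d}\big)\PP R^{-2}.
\end{equation}

\subsection{Higher derivative bounds}
We use the standard linear parabolic theory, namely the De Giorgi--Nash, $W^{2,1}_q$ and Schauder estimates; see \cite[Chapters III and IV]{LSU}.

\begin{lemma}\label{lem:reg}
Let $R\ge1$. Let $f\ge0$ be a continuous radial weak solution of \eqref{eq:visc} on $[t_1,t_2]\times\R^d$. Assume that $f\le L$, that $\MM\le L$, and that $a+\eps\ge1/L$ for $|v|\le2R$. Then for all $\alpha$ and $\tau>0$, the functions $\partial_v^\alpha f$ and $\partial_t\partial_v^\alpha f$ are continuous and bounded by $C(d,\alpha,L,R,\tau)$ on $[t_1+\tau,t_2]\times\{|v|\le R\}$. If $f(t_1)$ is smooth one may take $\tau=0$, and the constant then also depends on the derivatives of $f(t_1)$ in $\{|v|\le2R\}$.
\end{lemma}

\begin{proof}
By \eqref{eq:easy} and \eqref{eq:a0} the coefficients are bounded. The De Giorgi--Nash theorem gives a H\"older bound for $f$ on a smaller centered cylinder. We have
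$$
m=\int_0^1f(t,sv)s^{d-1}ds,\qquad p=\int_0^1f(t,sv)s^{d+1}ds,
$$
$$
a(t,v)=a(t,0)-|v|^2\int_0^1p(t,sv)s\,ds .
$$
So on centered cylinders $m$, $p$ and $a-a(t,0)$ are as regular as $f$.

It remains to treat $d\,a(t,0)=\int|v|^{2-d}f\dv$. Split this integral with a smooth cutoff supported in the unit ball and equal to one near the origin. The inner part is H\"older continuous in $t$ because $f$ is. The outer part is Lipschitz in $t$ by \eqref{eq:weak}.

The Schauder estimates now apply to the second form of \eqref{eq:visc}. Differentiating the equation in $v$ and iterating proves the lemma. The last assertion follows from the same estimates up to the initial time.
\end{proof}

\subsection{The fixed point argument}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Let $\mathcal K$ be the set of continuous radial $g$ on $[0,T]\times\R^d$ with $0\le g\le2N\la v\ra^{-d-3}$. It is convex, and closed in the uniform norm. For $g\in\mathcal K$, let $a_g,m_g,p_g$ be its coefficients \eqref{eq:coef}. Then $a_g+\la v\ra(m_g+p_g)\lesssim N$.

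Let $h$ be the unique solution in $L^\infty_tL^2_v\cap L^2_tH^1_v$ of the uniformly parabolic problem
$$
\partial_th=\nabla\cdot\big((a_g+\eps)\nabla h+m_ghv\big),\qquad h(0)=f_0 .
$$
It is radial, bounded and continuous. For $t>0$ it is a strong solution of
$$
\partial_th=(a_g+\eps)\Delta h+(m_g-p_g)\,v\cdot\nabla h+gh .
$$
The function $Ne^{C_d(1+N)t}\la v\ra^{-d-3}$ is a supersolution. Hence $h\in\mathcal K$ if $T=T(d,N)$ is small.

By the De Giorgi--Nash estimates up to $t=0$, the functions $h$ are equicontinuous. They decay uniformly, so they form a precompact set. If $g_n\to g$ in $\mathcal K$, the coefficients converge uniformly, and uniqueness for the linear problem gives $h_n\to h$. Schauder's theorem provides a fixed point, which is a radial solution by Lemma \ref{lem:reg}.

The same lemma shows that solutions on adjacent intervals join smoothly. If $f\le L$ and $\MM\le L$, then $a+m+p\lesssim L$, and the same supersolution gives \eqref{eq:weight}.
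\end{proof}

\subsection{Uniqueness}

\begin{lemma}\label{lem:uniq}
Let $f_1,f_2$ be radial solutions of \eqref{eq:landau} which are bounded and continuous on $[0,T]\times\R^d$ and agree at $t=0$. If $\nabla^2f_2$ is bounded for $|v|\le1$, then $f_1=f_2$.
\end{lemma}

\begin{proof}
For a radial solution put $y=(m-p)/2=r^{-d-2}\int_0^rM\,s\,ds$. Then
$$
m=r\partial_ry+(d+2)y,\qquad p=r\partial_ry+d\,y,\qquad a=(d-2)\int_r^\infty y\,s\,ds-r^2y .
$$
By \eqref{eq:visc}, $\partial_tM=r^{d-1}a\,\partial_rf+Mf$. Using \eqref{eq:ident} one checks that $r\,\partial_tM=\partial_r(a\,r^{d+1}\partial_rm+mP)$. Therefore
$$
\partial_ty=a\,\frac{\partial_rm}{r}+mp=a\Big(\partial_r^2y+\frac{d+3}{r}\partial_ry\Big)+mp .
$$
The difference $w=y_1-y_2$ solves the linear equation
\begin{align*}
\partial_tw={}&a_1\Big(\partial_r^2w+\frac{d+3}r\partial_rw\Big)+(p_1+m_2)\,r\partial_rw+\big((d+2)p_1+d\,m_2\big)w\\
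&+\frac{\partial_rm_2}{r}\Big((d-2)\int_r^\infty w\,s\,ds-r^2w\Big).
\end{align*}
Here $a_1,p_1,m_2$ are bounded. Also $|\partial_rm_2|/r\lesssim\la r\ra^{-2}$, by \eqref{eq:ident} for $r\ge1$ and by the bound on $\nabla^2f_2$ for $r\le1$.

Each solution has constant finite energy, so both have the mass $\MM$ of the initial value. Moreover $|2r^dy_i-\MM|\le\PP_ir^{-2}$. Thus $r^dw\to0$ as $r\to\infty$, uniformly in $t$.

Let $\psi=\eta e^{\Lambda t}\la r\ra^{-d}$ with $\eta>0$. If $|w|<\psi$ fails, it fails for the first time at some point with $t>0$. At that point the equation gives $\Lambda\psi\le C\psi$, with $C$ independent of $\eta$ and $\Lambda$. This is impossible for $\Lambda>C$. Letting $\eta\to0$ we get $w=0$, and so $f_1=f_2$.
\end{proof}

\section{Global existence theory}\label{sec:global}

In the first two subsections $f$ is a radial solution of \eqref{eq:visc} on $(0,T)$, with $0\le\eps\le1$. Integrating by parts in \eqref{eq:beta} gives
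\begin{equation}\label{eq:beta2}
\beta=\frac{d\,M-r^df}{P}.
\end{equation}
Since $f$ is smooth and positive, $\beta$ extends continuously to $r=0$. For $r\ge1$ it is at most $d\,\MM/P(1)$. Also $\liminf_{r\to\infty}r^df=0$. Hence
\begin{equation}\label{eq:betalow}
d\,\MM/\PP(t)\le\beta^*(t)<\infty .
\end{equation}

\subsection{Monotonicity of $\beta^*$}
Given a positive $C^1$ function $K(t)$, define
\begin{gather*}
X=KP-d\,M+r^df=(K-\beta)P,\qquad z=r^{-d-2}X,\\
\zeta=r^{-1}\partial_rf+Kf,\qquad \bar a=a+\eps,\qquad W=K\bar a-m .
\end{gather*}
Then $\partial_rX=r^{d+1}\zeta$. So $z(r)=\int_0^1\zeta(sr)s^{d+1}ds$ is a smooth even function of $r$, and
\begin{equation}\label{eq:zeta}
\zeta=r\partial_rz+(d+2)z .
\end{equation}
By \eqref{eq:ident} we have $\partial_rW=-Krp-(f-d\,m)/r=-rz$. Since $a$ and $m$ vanish at infinity,
\begin{equation}\label{eq:W}
W(r)=K\eps+\int_r^\infty z\,s\,ds .
\end{equation}

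\begin{lemma}\label{lem:z}
With $c=(d+2)(m-p)+f-2K\bar a$, we have
\begin{equation}\label{eq:z}
\partial_tz=\bar a\Big(\partial_r^2z+\frac{d+3}{r}\partial_rz\Big)+(m-p)\,r\partial_rz+cz+(K'+2KW)\,p .
\end{equation}
\end{lemma}

\begin{proof}
The flux in \eqref{eq:visc} is $\bar a\nabla f+mfv=jv$, where $j=\bar a\zeta-Wf$. Therefore
$$
\partial_tf=d\,j+r\partial_rj,\qquad\partial_tM=r^dj,\qquad\partial_tP=r^{d+2}j-2\int_0^rs^{d+1}j\,ds .
$$
The last integral can be computed exactly. Since $pX=zP$,
$$
\partial_r(\bar aX-WP)=\bar a\,r^{d+1}\zeta-rpX+rzP-Wr^{d+1}f=r^{d+1}j ,
$$
so the integral equals $\bar aX-WP$. Substitute these formulas into $\partial_tX$ and divide by $r^{d+2}$. This gives
$$
\partial_tz=r^{-1}\partial_rj+Kj-2K\bar az+(K'+2KW)p .
$$
Next, from $\partial_r\bar a=-rp$ and $\partial_rW=-rz$,
\begin{align*}
r^{-1}\partial_rj+Kj&=\bar a\,r^{-1}\partial_r\zeta-p\zeta+zf-W\zeta+K\bar a\zeta\\
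&=\bar a\,r^{-1}\partial_r\zeta+(m-p)\zeta+fz .
\end{align*}
Inserting \eqref{eq:zeta} yields \eqref{eq:z}.
\end{proof}

By \eqref{eq:W}, the non-local term $2KWp$ is non-negative whenever $z\ge0$. All our a priori bounds come from this sign, through the following lemma.

\begin{lemma}[Comparison lemma]\label{lem:key}
Let $[t_1,t_2]\subset(0,T)$. Let $K$, $R$, $\delta$ be positive continuous functions on $[t_1,t_2]$, with $K\in C^1$ and $K(t_1)>\beta^*(t_1)$. Suppose that on this interval
\begin{equation}\label{eq:keyhyp}
K\,P(t,R)-d\,\MM\ge\delta,\qquad K'+\frac2d\,K\delta R^{-d}>0 .
\end{equation}
Then $\beta^*(t)\le K(t)$ on $[t_1,t_2]$.
\end{lemma}

\begin{proof}
We show that $z=(K-\beta)p$ stays positive. It is positive at $t=t_1$. For $r\ge R(t)$, the first hypothesis gives $X\ge\delta$.

If positivity fails, then by compactness there are a first time $\bar t>t_1$ and a radius $\bar r<R(\bar t)$ with $z(\bar t,\bar r)=0$. We have $z(\bar t,\cdot)\ge0$. At $(\bar t,\bar r)$,
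$$
\partial_tz\le0,\qquad\partial_rz=0,\qquad\partial_r^2z\ge0 .
$$
If $\bar r=0$, then $r^{-1}\partial_rz$ is to be read as $\partial_r^2z$. By \eqref{eq:W},
$$
W(\bar t,\bar r)\ge\int_R^\infty\delta\,s^{-d-1}ds=\frac{\delta R^{-d}}{d}.
$$
Since $p>0$, equation \eqref{eq:z} and the second hypothesis give $\partial_tz(\bar t,\bar r)>0$. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:mon}
The function $\beta^*$ is non-increasing on $(0,T)$. If \eqref{eq:annulus} holds, then
\begin{equation}\label{eq:liyau}
\beta^*(t)\le\frac1{\kappa\min\{t,t_*\}},\qquad\kappa=\frac{c_0}{2dR_0^d},\quad t_*=\min\Big\{t_0,\frac{c_0}{4d\kappa\MM}\Big\}.
\end{equation}
\end{prop}

\begin{proof}
Fix $t_1<t_2$ and $\eta>0$, and take $K=\beta^*(t_1)+\eta(1+t-t_1)$. By \eqref{eq:cons} and \eqref{eq:betalow},
$$
K(t)\PP(t)\ge d\,\MM+\eta\PP(t_1).
$$
By Dini's theorem, $P(t,R)\to\PP(t)$ uniformly on $[t_1,t_2]$ as $R\to\infty$. So \eqref{eq:keyhyp} holds with $\delta=\eta\PP(t_1)/2$ and a large constant $R$. Letting $\eta\to0$ gives $\beta^*(t_2)\le\beta^*(t_1)$.

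For \eqref{eq:liyau}, let $0<t_1<t_2\le t_*$ and take
$$
K=\frac1{\kappa(t-t_1)+\eta},\qquad R=R_0,\qquad\delta=\frac{Kc_0}2 .
$$
For small $\eta$ we have $K(t_1)>\beta^*(t_1)$, and $Kc_0\ge2d\,\MM$ on $[t_1,t_2]$. The latter gives the first condition in \eqref{eq:keyhyp}. The second reads $-\kappa K^2+2\kappa K^2>0$. Now let $\eta\to0$ and then $t_1\to0$. For $t>t_*$ use the monotonicity of $\beta^*$.
\end{proof}

\subsection{Controlling the coefficients and the solution}
We need the local boundedness theorem for parabolic equations \cite{AS}, \cite[Chapter VI]{L}, in the following form. Let $g\ge0$ be a classical solution of $\partial_tg=\nabla\cdot(\sigma\nabla g+bg)$ in $Q=(-1,0]\times\{x\in\R^n:|x|<1\}$, with $\Lambda^{-1}\le\sigma\le\Lambda$ and $|b|\le\Lambda$. Then
\begin{equation}\label{eq:moser}
g(0,0)\le C(n,\Lambda)\iint_Qg\,dx\,dt .
\end{equation}

\begin{prop}\label{prop:bound}
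Suppose that $\beta^*\le K$ on $[t_1,t_2]$, for a constant $K$. Then on this interval
\begin{equation}\label{eq:mbound}
\sup_rm\le m_*:=\frac{2\MM K^{d/2}}{d-2}.
\end{equation}
Suppose also that $\PP\le L$ and $L^{-1}\le\MM\le L$ there, and let $0<\tau\le1$. Then
$$
a\approx\la v\ra^{-d}\quad\text{on }[t_1,t_2],\qquad f\lesssim\la v\ra^{1-\frac d2}\quad\text{on }[t_1+\tau,t_2].
$$
The constants depend only on $d$, $K$, $L$ and $\tau$.
\end{prop}

\begin{proof}
Since $z\ge0$, formula \eqref{eq:W} gives $m\le Ka$. Apply \eqref{eq:a0} with $\rho=K^{-1/2}$:
$$
\sup m\le\frac12\sup m+\frac{\MM K^{d/2}}{d-2}.
$$
The supremum is finite at each time, so \eqref{eq:mbound} follows. With \eqref{eq:easy} and \eqref{eq:a0} we get $m+a\lesssim\la v\ra^{-d}$.

For the lower bound on $a$, define $\rho_1$ and $R_1$ by $m_*\rho_1^d=LR_1^{-2}=\MM/4$. Then at least half of the mass lies in $\{\rho_1\le|v|\le R_1\}$. So $P(R_1)\ge\rho_1^2\MM/2$, and \eqref{eq:alow} gives $a\gtrsim\la v\ra^{-d}$.

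Now fix $t\in[t_1+\tau,t_2]$ and $v_0\in\R^d$, and put $r_0=|v_0|$. If $r_0\le4$, rescale the cylinder $(t-\tau,t]\times\{|v-v_0|<\sqrt\tau\}$ to $Q$ and apply \eqref{eq:moser} with $n=d$. This gives $f(t,v_0)\lesssim\tau^{-d/2}\MM$.

If $r_0>4$, we use the one-dimensional equation for $g=r^{d-1}f$:
$$
\partial_tg=\partial_r\big(\bar a\,\partial_rg+bg\big),\qquad b=rm-\frac{(d-1)\bar a}{r}.
$$
Let $\omega=\eps+r_0^{-d}$ and $\ell=\sqrt{\tau\omega}<2$. For $|r-r_0|<\ell$ we have $\bar a\approx\omega$ and $|b|\lesssim r_0^{1-d}+\omega$. Rescale $(t-\tau,t]\times(r_0-\ell,r_0+\ell)$ to $Q$. The new diffusion coefficient is $\bar a/\omega\approx1$. The new drift is bounded by $|b|/\sqrt\omega\lesssim r_0^{1-d/2}+1$. So \eqref{eq:moser} with $n=1$ gives
$$
r_0^{d-1}f(t,v_0)\lesssim\MM/\ell\le\MM\,\tau^{-1/2}r_0^{d/2}. \qedhere
$$
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:mon}]
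Take $\eps=0$, so that $\MM$ and $\PP$ are constant. The statement about $\beta^*$ is \eqref{eq:betalow} together with Proposition \ref{prop:mon}. Inequality \eqref{eq:morrey} is \eqref{eq:mbound} with $K=\beta^*(t)$. The pointwise bound follows from Proposition \ref{prop:bound} with $t_1=\tau/2$ and $K=\beta^*(\tau/2)$, since the constants there do not depend on $t_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Existence.} By truncating and mollifying $\mu$, choose non-zero radial $0\le f_{0,n}\in C_c^\infty$ which converge to $\mu$ against all continuous functions of at most quadratic growth. Solve \eqref{eq:visc} with $\eps=1/n$ and initial value $f_{0,n}$ by Proposition \ref{prop:local}.

On a bounded time interval, every continuation of this solution obeys a fixed bound in $L^\infty$, by \eqref{eq:cons} and Propositions \ref{prop:mon} and \ref{prop:bound}. Then \eqref{eq:weight} bounds the weighted norm that determines the local existence time. Repeating the local construction therefore gives a global solution $f_n$.

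Since $\mu$ is not supported at the origin, \eqref{eq:annulus} holds for all large $n$, with $R_0,c_0,t_0$ independent of $n$. So does \eqref{eq:liyau}. By \eqref{eq:cons} the energies are bounded uniformly for $t\le n$. For each $\tau>0$, Proposition \ref{prop:bound} now gives
$$
f_n\lesssim\la v\ra^{1-d/2},\qquad a_n\approx\la v\ra^{-d}\qquad\text{on }[\tau,n],
$$
uniformly in $n$. By Lemma \ref{lem:reg}, a subsequence converges locally uniformly on $(0,\infty)\times\R^d$, together with all $v$-derivatives. Call the limit $f$.

By \eqref{eq:tail}, the energy of $f_n$ outside a large ball is small, uniformly in $n$ and on bounded time intervals. Thus the coefficients converge, and $f$ is a radial solution of \eqref{eq:landau} with the mass and energy of $\mu$. It satisfies \eqref{eq:mainbound}.

If $\phi\in C_c^\infty$ is radial and constant near the origin, then by \eqref{eq:easy} and \eqref{eq:weak} the functions $t\mapsto\int\phi f_n\,dv$ are uniformly Lipschitz on $[0,\infty)$. Such $\phi$ are dense among radial continuous functions vanishing at infinity. Since the energy is bounded, $f(t)\,dv\rightharpoonup\mu$ as $t\to0$.

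\emph{Smooth data.} If $\mu=f_0\,dv$ with $f_0\in C^\infty\cap L^\infty$, take $f_{0,n}=\chi(v/n)f_0$ for a radial cutoff $0\le\chi\le1$. Comparison with the equation $u'=u^2$ gives $f_n\le2\|f_0\|_{L^\infty}$ for $t\le1/(2\|f_0\|_{L^\infty})$. By \eqref{eq:alow} and \eqref{eq:annulus}, $a_n\gtrsim\la v\ra^{-d}$ for $t\le t_0$. So Lemma \ref{lem:reg} applies up to $t=0$. The limit $f$ is then bounded and continuous on $[0,\infty)\times\R^d$, with locally bounded $v$-derivatives. Uniqueness follows from Lemma \ref{lem:uniq}.

\emph{The limit of $\beta^*$.} Let $\Theta=\PP/(d\,\MM)$ be the temperature of $f_\infty$. We claim that
\begin{equation}\label{eq:betalim}
\lim_{t\to\infty}\beta^*(t)=1/\Theta .
\end{equation}
Integrate \eqref{eq:tail} over $[1,t]$, with $\eps=0$ and $R=t^{1/d}$. This gives
$$
\PP-P(t,2t^{1/d})\le\int\phi_{t^{1/d}}\,f(1)\dv+Ct^{-2/d}\longrightarrow0 .
$$
Fix $K_1>1/\Theta$, and put $\delta=(K_1\PP-d\,\MM)/2>0$ and $R(t)=2t^{1/d}$. There is $t_1$ such that $K_1P(t,R(t))-d\,\MM\ge\delta$ for all $t\ge t_1$. Choose $K_2>\max\{K_1,\beta^*(t_1)\}$ and set
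$$
K(t)=K_2\,(t/t_1)^{-\nu},\qquad\nu=2^{-d}\delta/d .
$$
Then $K'+\frac2dK\delta R^{-d}=\nu K/t>0$. So Lemma \ref{lem:key} applies up to the time $t_2$ at which $K(t_2)=K_1$, and $\beta^*(t_2)\le K_1$. Monotonicity and \eqref{eq:betalow} now give \eqref{eq:betalim}.

It follows that no energy escapes to infinity. Indeed, for each $t$ and $R$ there is $r\in[R,2R]$ with $r^df\le2(\MM-M(R))\le2\PP R^{-2}$. Evaluating \eqref{eq:beta2} at this $r$ gives
$$
\beta^*(t)\,P(t,2R)\ge d\,\MM-(d+2)\PP R^{-2}.
$$
Together with \eqref{eq:betalim}, this yields
\begin{equation}\label{eq:tight}
\liminf_{t\to\infty}P(t,2R)\ge\PP-CR^{-2}.
\end{equation}

\emph{Convergence to equilibrium.} For $t\ge1$ the solution is bounded and has fixed mass and energy, so $\int f|\log f|\,dv$ is bounded. We have
$$
\partial_t(f\log f)=\nabla\cdot\big(a\nabla(f\log f)+mv\,f\log f\big)-a\frac{|\nabla f|^2}{f}+f^2 .
$$
Test this against $\chi(v/R)$ and let $R\to\infty$. We find that $\int_1^tD\,ds$ is bounded uniformly in $t$, where $D=\int\big(a|\nabla f|^2/f-f^2\big)\dv$.

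Next observe that
$$
r^da(r)=\frac1d\int_0^\infty\min\{r,s\}^df(s)\,s\,ds,\qquad M(r)=-\frac1d\int_0^\infty\min\{r,s\}^d\,\partial_sf\,ds .
$$
Put $h=\partial_rf/(rf)$. Whenever $D$ is finite, expanding the square below and using $-\int_0^\infty M\,\partial_rf\,dr=\int f^2\dv$ shows that
$$
D=\frac1{2d}\int_0^\infty\!\!\int_0^\infty\min\{r,s\}^df(r)f(s)\big(h(r)-h(s)\big)^2\,rs\,dr\,ds .
$$
Hence $D\ge0$ and $\int_1^\infty D\,dt<\infty$.

Let $t_n\to\infty$. By Proposition \ref{prop:bound} and Lemma \ref{lem:reg}, a subsequence of $f(t_n+\cdot)$ converges locally uniformly, with its $v$-derivatives, to a radial solution $F$ on $(-1,1)$. By \eqref{eq:tight}, $F$ has the mass and energy of $\mu$. In particular $F>0$. By Fatou's lemma and continuity, the double integral above vanishes for $F$ at every time. So $\partial_rF/(rF)$ is independent of $r$, which forces $F=f_\infty$.

Thus $f(t)\to f_\infty$ locally uniformly. The convergence is uniform by \eqref{eq:mainbound}. It holds in $L^1(\la v\ra^2dv)$ by Scheff\'e's lemma, because the masses and energies agree.
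\end{proof}

\end{document}
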